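\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[totalwidth=160mm, totalheight=245mm]{geometry}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ii}{{\bf i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{main-theorem}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{que}[theo]{Question}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rem}[theo]{Remark}

\title{\Large On Arc-like Julia Components and the Range of the Lambda Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
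\begin{document}
\maketitle

\begin{abstract}
We construct a rational map such that every non-degenerate arc-like continuum is homeomorphic to a component of its Julia set $J$. These components are wandering and buried, and each is an atom of $J$. It follows that the lambda function $\lambda_J$ takes every value in $\bbN\cup\{\infty\}$, and so does the gap in the quantified Torhorst Theorem. The main ingredient is a quadratic polynomial, obtained from infinitely many satellite bifurcations, whose equipotentials wind around two marked points in a prescribed pattern.

\textbf{Keywords.} \emph{Julia Component, Arc-like Continuum, Lambda Function, Parabolic Implosion}

\textbf{Math Subject Classification 2020: Primary 37F10, Secondary 37F20, 54F15.}
\end{abstract}

\section{Julia Components and Motivations}

Among the upper semi-continuous decompositions of a compactum $K\subset\hat{\bbC}$ into continua, there is a finest one whose quotient is a {\bf Peano compactum} \cite{LLY}. The latter term means that the components are locally connected and that only finitely many of them exceed any given positive diameter. The elements of this decomposition are the {\bf atoms} of $K$. The construction grew out of the locally connected models of polynomial Julia sets \cite{BCO}.

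Feng, Luo and Yao \cite{FLY} iterate it. Starting from $x\in K$, pass to the atom of $K$ through $x$, then to the atom of that atom through $x$, and so on. The {\bf lambda function} $\lambda_K(x)\in\bbN\cup\{\infty\}$ counts the non-degenerate terms of this sequence of atoms. Off $K$ it is zero. Their main result compares $\lambda_K$ with the envelope $\tilde\lambda_K=\sup_U\lambda_{\partial U}$, where $U$ runs over the components of $\hat{\bbC}\setminus K$.

\begin{theorem*}[{\bf Quantified Torhorst Theorem} \cite{FLY}]
Every compactum $K\subset\hat{\bbC}$ satisfies $\tilde\lambda_K\le\lambda_K$.
\end{theorem*}

The motivation in \cite{FLY} is dynamical. That paper asks for upper bounds on the lambda function of the Mandelbrot set, and studies the lambda functions of Julia sets. Behind these matters lies a basic problem: {\bf which continua can be atoms, or components, of the Julia set of a rational map?}

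The classical answers are short lists. A Julia component is {\bf wandering} if its forward images are pairwise distinct, and {\bf buried} if it misses the boundary of every Fatou component. Wandering Julia components of polynomials are points, by the solution of the Branner--Hubbard conjecture \cite{KS,QY}. McMullen \cite{McM} found rational maps with wandering Jordan curves. For geometrically finite maps nothing else occurs.

\begin{theorem*}[{\bf Pilgrim--Tan} \cite{PT}]
A wandering Julia component of a geometrically finite rational map is a point or a Jordan curve.
\end{theorem*}

For cubic rational maps, a wandering Julia component eventually has at most two complementary components \cite{CPY}. In every degree, Zeng \cite{Zeng} has recently shown that a wandering component that is not buried is a point. On the side of connected Julia sets, it is a long-standing question whether one can be an indecomposable continuum \cite{CMMR}.

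Transcendental dynamics is known to be much richer. Recall that a continuum is {\bf arc-like} if for each $\varepsilon>0$ it has a map onto $[0,1]$ with fibers of diameter less than $\varepsilon$. Equivalently, it is an inverse limit of copies of $[0,1]$ with continuous surjective bonding maps \cite[Theorem 12.19]{Nadler}. The arc, the $\sin(1/x)$ curve, the Knaster continua and the pseudo-arc are all arc-like.

\begin{theorem*}[{\bf Rempe} \cite{Rempe}]
There is a transcendental entire function such that every arc-like continuum with a terminal point is homeomorphic to $C\cup\{\infty\}$ for some component $C$ of its Julia set.
\end{theorem*}

The function in that theorem is built by freely shaping a tract near infinity. A rational map offers only finitely many parameters. We will show that the same universality nevertheless holds for rational maps, with no condition on terminal points.

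\section{Main Results}

\begin{main-theorem}\label{universal}
There is a rational map $f$, with Julia set $J$, such that every non-degenerate arc-like continuum is homeomorphic to a component $K$ of $J$. This component can be chosen to be wandering, buried, and an atom of $J$.
\end{main-theorem}

Thus the list of Pilgrim and Tan has no finite, or even countable, replacement for general rational maps. Theorem \ref{universal} also determines which values the lambda function of a Julia set can take.

\begin{main-theorem}\label{range}
For the Julia set $J$ in Theorem \ref{universal}, both $\lambda_J$ and $\lambda_J-\tilde\lambda_J$ take every value in $\bbN\cup\{\infty\}$.
\end{main-theorem}

All of these continua are encoded in one quadratic polynomial. For $c$ in the Mandelbrot set $\M$, let $K_c$ be the filled Julia set of $Q_c(x)=x^2+c$. Let $\Omega_c=\bbC\setminus K_c$, let $\varphi_c$ be the B\"ottcher map, and let $G_c$ be the Green function. We write
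\[b_c(\ell)=\varphi_c^{-1}(e^\ell)\qquad(\re\ell>0).\]

\begin{main-theorem}\label{winding}
There exist $c\in\M$ and a rational function $\rho$ of degree four, with poles $0,\frac12,\infty$ and with all finite critical values in $K_c$, for which the following holds. There is a univalent branch $Y$ of $\rho^{-1}$ on $\Omega_c\cup\{\infty\}$ with $Y(\infty)=\frac12$. Given a continuous $g:[0,1]\to\bbR$ and $\varepsilon>0$, we can find an arbitrarily large integer $k$, an integer $m\ge1$, a number $\kappa\in\bbR$ and an embedding $\tau:[0,1]\to(0,1)$ such that
\begin{itemize}
\item[(i)] $\left|3^{-k}\arg Y\big(b_c(t+2\pi\ii\tau(x))\big)+\kappa-g(x)\right|<\varepsilon$ for $x\in[0,1]$ and $5\le2^mt\le10$;
\item[(ii)] on $\{G_c\ge5\cdot2^{-m}\}\cup\{\infty\}$, the values of $3^{-k}\arg Y+\kappa$ lie within $\varepsilon$ of $g([0,1])$.
\end{itemize}
Here $\arg Y$ is a fixed continuous branch.
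\end{main-theorem}

In other words, the $3^k$-th root of $Y$ sends a disk bounded by an equipotential onto a thin disk, and part of the equipotential runs back and forth along that thin disk as $g$ dictates. In our rational map these roots are inverse branches of iterates. Nesting the thin disks then produces any inverse limit of arcs.

\begin{rem}
The parameter $c$ comes from the scheme that Douady and Hubbard used to produce non-locally connected Julia sets; see \cite{MilnorLC}. S\o rensen \cite{Sorensen} studied non-landing rays in that scheme. What we add is control, with an error independent of the number of bifurcations, of how the whole basin winds around two points. The expanding annulus in Section \ref{realization} is modelled on McMullen's example \cite{McM}. Approximating bonding maps by inverse branches is the method of \cite{Rempe}.
\end{rem}

Section \ref{one-step} analyzes a single satellite bifurcation. Section \ref{tower} repeats it and proves Theorem \ref{winding}. Theorem \ref{universal} is proved in Section \ref{realization}. Section \ref{examples} contains examples and the proof for Theorem \ref{range}.

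\section{One Satellite Bifurcation}\label{one-step}

The ray of angle $\theta$ is parametrized by potential, $R(t)=b_c(t+2\pi\ii\theta)$. We call $R(0,s]$ its {\bf tail below $s$}. Convergence of paths means uniform convergence after reparametrization.

A {\bf marked pair} $(c,z)$ consists of $c\in\M$ and $z\in K_c\setminus\{c\}$. It determines the branched covering
\[\xi\mapsto\frac{z+c}{2}+\frac{z-c}{2}\cos\xi,\]
which sends the even multiples of $\pi$ to $z$ and the odd multiples to $c$. Its deck transformations are $\xi\mapsto\pm\xi+2\pi j$. If a path avoids $c$ and $z$, except possibly at its ends, its {\bf oscillation} is the diameter of the real part of any of its lifts.

Let $\xi_{c,z}(\ell)$ be a lift of $b_c(\ell)$ with $\im\xi_{c,z}\to-\infty$ as $\re\ell\to+\infty$. It is unique up to adding a multiple of $2\pi$, and we always choose it to depend continuously on $(c,z)$.

\begin{lemma}\label{barrier}
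If a path $\Sigma$ from $z$ to $\infty$ has oscillation at most $C$, then every path disjoint from $\Sigma$ has oscillation at most $2C+2\pi$.
\end{lemma}
\begin{proof}
The two lifts of $\Sigma$ starting at $2\pi j$ form a path from $-\ii\infty$ to $+\ii\infty$ in the strip $|\re\xi-2\pi j|\le C$. A lift of the other path cannot cross any of these strips.
\end{proof}

Call $c$ {\bf satellite parabolic} if $Q_c$ has a cycle whose multiplier is a primitive $\nu$-th root of unity with $\nu\ge2$. We use the following standard facts about such a parameter \cite{DH,MilnorOP}.
\begin{itemize}
\item $K_c$ is locally connected and its interior components are Jordan domains. Such a component is periodic if its boundary contains a periodic point.
\item Let $B$ be the Fatou component containing $c$, let $q$ be its period, and put $F=Q_c^q$. Then $F:B\to B$ has degree two and critical value $c$. The only fixed point of $F$ on $\partial B$ is a parabolic point $z$.
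\item Exactly $\nu$ rays land at $z$, one in each repelling petal, and $F$ fixes each of them. Each of the $\nu$ sectors between them contains exactly one bounded Fatou component with $z$ on its boundary. We call these components the {\bf ears}.
\item The sector $W$ containing $B$ has angular width at most $1/\nu$. Its boundary rays $R^\pm$ have angles $0<\theta^-<\theta^+<1$.
\item The parameter $c$ is the root of a hyperbolic component of period $q$. For any other parameter on the boundary of that component, the rays of angles $\theta^\pm$ land at a common repelling point, and the sector between them contains the critical value.
\end{itemize}
Put $K^W=K_c\cap\overline W$. Let $Z$ be the union of $K^W$ and the closures of the ears.

Consider the marked pair $(c,z)$. Lift a path in $\overline W\setminus\{z\}$ from $\infty$ to $c$, beginning with the branch $\xi_{c,z}$ on angles in $[\theta^-,\theta^+]$. Since $W$ is simply connected and $c$ is its only branch value, the endpoint of the lift does not depend on the path. This odd multiple of $\pi$ is the {\bf position} $\omega$ of $c$. The lifts of $R^\pm$ end at even multiples $p^\pm$ of $\pi$. Since $\partial W$ encircles $c$ once, we have
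\begin{equation}\label{symmetric}
p^-+p^+=2\omega.
\end{equation}

Our aim in this section is the following result. The subscript $a$ marks objects attached to $c_a$.

\begin{proposition}\label{step}
Let $c$ be satellite parabolic. Let $R$ be either of $R^\pm$, with angle $\theta$, and let $p$ be the corresponding point $p^\pm$. There is a sequence of satellite parabolic parameters $c_a\to c$, with $z_a\to z$, having the following properties.
\begin{itemize}
\item[(1)] The rays of $Q_{c_a}$ with angles $\theta^\pm$ land at a common repelling point, and the open sector between them contains $c_a$ and $z_a$. Both angles $\theta_a^\pm$ tend to $\theta$.
\item[(2)] For each $s>0$, the tails below $s$ of the rays of $Q_{c_a}$ with angles $\theta^\pm,\theta_a^\pm$ accumulate only in $Z\cup R^-(0,s]\cup R^+(0,s]$.
\item[(3)] The sets $Z_a$ accumulate only in $K^W$.
\item[(4)] Some ray $\gamma_a^*\not\subset\partial W_a$ lands at $z_a$ and has angle tending to $\theta$. For each $s>0$, its tail below $s$ accumulates only in $R(0,s]\cup\{z\}$.
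\item[(5)] The position of $c_a$ is $\omega_a=2p-\omega$.
\end{itemize}
\end{proposition}

By complex conjugation, it suffices to treat the ray $R$ for which $B$ lies on the upper side in the repelling Fatou coordinate. Let $c_a$ be the boundary point of the above hyperbolic component at which the cycle of period $q$ has multiplier $e^{2\pi\ii/a}$. Here $a$ is a large integer. Put $F_a=Q_{c_a}^q$.

Let $\Phi:B\to\bbC$ be the attracting Fatou coordinate with $\Phi(c)=0$. The symbol $\Phi^{-1}$ denotes its inverse on an attracting petal. We quote the theory of parabolic implosion of Douady and Lavaurs \cite{Douady}, in the form given by Shishikura \cite[Sections 4, 7 and Appendix]{Sh98}, \cite{Sh00}. See also \cite{Oudkerk} for several petals.

\begin{theorem*}[{\bf Perturbed Fatou Coordinates}]
There are $r>0$ and an entire map $\psi$, with $\psi(w+1)=F(\psi(w))$, that sends $\{\re w<-r\}$ univalently onto a repelling petal containing a tail of $R$. For large $a$ there are holomorphic maps $\psi_a$ on $\{\re w>r-a\}$, with $\psi_a(w+1)=F_a(\psi_a(w))$, that satisfy the following. Write $T_a=\{r-a<\re w<-r\}$.
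\begin{itemize}
\item[(F1)] Locally uniformly, $\psi_a\to\psi$ on $\bbC$ and $\psi_a(\cdot-a)\to\Phi^{-1}$ on $\{\re w>r\}$.
\item[(F2)] For each $\varepsilon>0$ there is $M$ such that, for all large $a$, we have $|\psi_a(w)-z|<\varepsilon$ whenever $w\in T_a$ and $|w|,|w+a|>M$.
\item[(F3)] On $T_a$ the map $\psi_a$ omits a point $z_a$ of the neutral cycle. As $\im w\to+\infty$ in $T_a$, we have $\psi_a\to z_a$ and $\psi_a'/(\psi_a-z_a)\to2\pi\ii/a$.
\item[(F4)] $\psi$ maps $\{\im w>r\}$ into $B$. On this half-plane $E=\Phi\circ\psi$ is the uniform limit of holomorphic maps $E_a$ that commute with $w\mapsto w+1$. They satisfy $E_a(w)-w\to0$ as $\im w\to+\infty$, and $\psi_a(E_a(w)-a)=\psi_a(w)$ for $\re w>2r$.
\end{itemize}
\end{theorem*}

To explain the normalization, we recall the construction. Take a suitable local coordinate $\zeta$ and put $u=\zeta^\nu$. On the sheet that contains $B$ and $R$, the map $F_a$ becomes $u+u(u-u_a)(1+O(|u|+|u_a|))$, where $u_a\sim2\pi\ii/a$ represents $z_a$. The substitution $u=u_a/(1-e^{2\pi\ii v/a})$ turns this into a map close to $v\mapsto v+1$. The inverse of its Fatou coordinate, read in the dynamical plane, is $\psi_a$. As the multiplier at $z_a$ is exactly $e^{2\pi\ii/a}$, the derivative of this Fatou coordinate tends to $1$ as $\im v\to+\infty$. This yields (F3) and $E_a(w)-w\to0$. The latter limit fixes the additive constant for which both limits in (F1) hold.

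A {\bf high half-strip} is a set $\{|\re w|\le M,\ \im w\ge h\}$ with $h$ large in terms of $M$. Applying a bounded iterate of $F_a$, we see that (F3) holds on such a set, and that $\psi_a$ maps it close to $z$.

Let $V$ be the component of $\psi^{-1}(B)$ containing $\{\im w>r\}$. Then $V+1=V$, and $E=\Phi\circ\psi$ is defined on $V$. On a compact subset of $B$, for a fixed large $k$, the equation $F_a^k(x)=\psi_a(\Phi_a(x)+k-a)$ defines maps $\Phi_a\to\Phi$. So $E_a=\Phi_a\circ\psi_a$ extends to any compact subset of $V$ for large $a$, converges there to $E$, and satisfies
\begin{equation}\label{return}
F_a^a\circ\psi_a=\psi_a\circ E_a.
\end{equation}
The map $\psi$ is a covering over the complement of the postcritical closure of $Q_c$, and $\Phi$ is a covering over $\bbC\setminus\bbZ$. The postcritical points in $B$ lie in $\Phi^{-1}(\bbZ)$. Hence $E:V\to\bbC$ is a covering over $\bbC\setminus\bbZ$.

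\begin{lemma}\label{horn}
The germ induced by $E$ in the coordinate $y=e^{2\pi\ii w}$ has the form $y+e_2y^2+\cdots$ with $e_2\ne0$. There is an arc $A\subset V$ from $0$ to $+\ii\infty$, asymptotically vertical, such that $E(A)\subset A$ and the translates $A+j$, $j\in\bbZ$, are pairwise disjoint.
\end{lemma}
\begin{proof}
This is Fatou's classical argument. The germ is tangent to the identity. It is not the identity, for otherwise $V\supset\bbC\setminus\bbZ$ and $\psi$ would be bounded.

Each attracting direction gives a map $\chi$ from a right half-plane to $V$ with $\chi(s+1)=E(\chi(s))$ and with $e^{2\pi\ii\chi}$ injective. If the image of $\chi$ misses $\bbZ$, the covering property extends $\chi$ one unit to the left, and both properties persist. This cannot continue indefinitely, since $\psi\circ\chi$ would be bounded, entire and non-constant. So $\chi(s_0)\in\bbZ$ for some $s_0$, and after a translation $\chi(s_0)=0$.

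Hence the orbit of $y=1$ converges to $0$ along every attracting direction. There is therefore only one such direction, and $e_2\neq0$. Take $A=\chi(s_0+[0,\infty))$.
\end{proof}

Put $U(w)=-e^{-2\pi\ii w}/e_2$. For a large constant $M_0$, the maps $E$ and $E_a$ change $U$ by $1$ with an error less than $\frac14$ where $|U|>M_0$. Their local inverses change it by $-1$ with a similar error. Let $\Pi^\pm=\{\pm\re U>M_0\}$. Each component of these sets lies in a vertical half-strip of width $\frac12$. The components of $\Pi^+$ are invariant under $E$ and $E_a$. Those of $\Pi^-$ are invariant under the local inverses. In both cases orbits tend to $+\ii\infty$. We take $M_0$ so large that $\Pi^-$ misses $A+\bbZ$.

\begin{lemma}\label{axis}
The point $z_a$ is the parabolic point on $\partial B_a$. There are paths $\alpha_a$ in $B_a$ from $c_a$ to $z_a$ that converge to an arc $\alpha$ in $B$ from $c$ to $z$ with $\Phi(\alpha)=A$. The final part of $\alpha_a$ is $\psi_a(E_a^{-1}(A'))$, where $A'$ is a fixed final part of $A$ and $E_a^{-1}$ is the local inverse.
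\end{lemma}
\begin{proof}
Let $A_a$ be $A$ preceded by the short segment from $\Phi_a(c_a)$ to $0$. A bounded iterate of $E_a$ maps $A_a$ into $\Pi^+$. Fix a large $k$. The path $\psi_a(A_a+k-a)$ runs from $F_a^k(c_a)$ to $z_a$, and by (\ref{return}) it lies in the basin of $z_a$ under $F_a^a$. So it lies in $F_a^k(B_a)$. As $F_a$ fixes every point of the neutral cycle, the parabolic point on $\partial B_a$ is $z_a$.

Since $k<a$, the map $F_a^k$ is injective on $\overline{B_a}$. Let $\alpha_a$ be the pullback of our path. The limit path $\Phi^{-1}(A+k)$ misses the critical values of $F^k$. So $\alpha_a$ converges to the lift $\alpha$ of this limit that starts at $c$, and $\alpha$ ends at $\lim z_a=z$. The last assertion follows from (F4) and the injectivity of $F_a^k$ near $z$.
\end{proof}

We next transfer rays to the $w$-plane. Let $L$ be the lift under $\psi$ of $\ell\mapsto b_c(\ell+2\pi\ii\theta)$ for which $\re L(t)<-r$ when $t>0$ is small. Then $L(2^q\ell)=L(\ell)+1$.

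The image of $L$ is all of $\psi^{-1}(\Omega_c)$. Indeed, by local connectedness, a point of $\Omega_c$ near $z$ has small potential and an angle close to that of a ray landing at $z$. For each such ray, these points fill a small connected set that misses the attracting petals. This set therefore lies in the repelling petal of the ray. Now apply this to $\psi(w-n)$ for $w\in\psi^{-1}(\Omega_c)$ and large $n$.

On any cone $|\im\ell|\le C\re\ell$, we can invert $\psi_a$ on a fundamental piece of $\ell\mapsto2^q\ell$ and extend by $L_a(2^q\ell)=L_a(\ell)+1$. This gives holomorphic maps $L_a\to L$, uniformly on the cone. We have $L_a(\ell)=\log|\ell|/\log2^q+O(1)$. By analytic continuation,
\begin{equation}\label{gate}
b_{c_a}(\ell+2\pi\ii\theta)=\psi_a(L_a(\ell))\qquad\text{for $\ell$ in the cone with }|\ell|\ge C'2^{-qa},
\end{equation}
where $C'$ does not depend on $a$.

\begin{lemma}\label{ray}
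Let $\Pi$ be a component of $\Pi^-$ lying far enough to the left. There is $\delta\in\bbR$ such that the angle $\theta_*=\theta+\delta/2\pi$ differs from $\theta$, is sent to $\theta$ by some power of $2^q$, and has the following property. Put $\delta_a=\delta/(1-2^{-qa})$. For large $a$, the ray $\gamma_a$ of angle $\theta+\delta_a/2\pi$ lands at $z_a$, and $\gamma_a(0,1]=\psi_a(\Gamma_a)$ for a path $\Gamma_a$ from $L_a(1+\ii\delta_a)$ to $+\ii\infty$. This path lies in the union of $\Pi$ and a fixed compact set. For each $T\ge1$, its part with potential at most $2^{-qa}T$ lies in the union of $\Pi$ and a fixed compact subset of $V$.
\end{lemma}
\begin{proof}
{\bf Step 1. An inverse branch.} The domain $X=\bbC\setminus(A+\bbZ)$ is simply connected and misses $\bbZ$. So the local inverse of $E$ on $\Pi$ extends to a map $S:X\to V$. As $E(A)\subset A$, we have $S(X)\subset X$.

Every compact set $C\subset X$ is mapped into $\Pi$ by some iterate of $S$. To see this, assume that $C$ is connected and meets $\Pi$. The sets $S^n(C)$ have bounded hyperbolic diameter in $X$, and contain points of $\Pi$ that tend to $+\ii\infty$. The hyperbolic density of $X$ is bounded below in the upper half-plane. Hence $S^n(C)\to+\ii\infty$ uniformly. For large $n$, the map $S$ thus agrees on $S^n(C)$ with the local inverse, which decreases $\re U$ by at least $\frac12$. The assertion follows.

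{\bf Step 2. A preimage of $z$.} The map $\Theta=\psi\circ S:X\to B$ satisfies $\Phi\circ\Theta={\rm id}$. The image of $L$ misses $V$, so it lies in $X$. For large $k$ we have
\begin{equation}\label{theta}
F^k\circ\Theta\circ L=\Phi^{-1}(L+k)
\end{equation}
at $\ell=1$, and hence on any given half-strip $\{\re\ell\ge1,\ |\im\ell|\le C\}$. So $\Theta(L(\ell))$ tends to a point $z_*\in F^{-k}(z)$ as $\ell\to\infty$ in such a half-strip.

We claim that $z_*\neq z$. The preimage of $\alpha$ under $F:B\to B$ is a crosscut of $B$ with exactly one end at $z$. On it $\Phi$ takes values in $A-1$, so $\Theta(X)$ misses it. Take a high horizontal segment that starts in $\Pi$ and ends far to the right. By Lemma \ref{axis}, its image under $\psi$ crosses the crosscut exactly once. By (F4), this image ends in the petal $\Phi^{-1}(\{\re w>M\})$, which misses the crosscut when $M$ is large. Thus $\Theta(X)$ is disjoint from that petal. If $z_*=z$, then (\ref{theta}) and the injectivity of $F^k$ near $z$ would give $\Theta(L(t))=\Phi^{-1}(L(t))$ for large $t$. This contradiction proves the claim.

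Consequently $z_*$ is outside the postcritical closure, and $S(L(\ell))$ tends to a point $w_*$ with $\psi(w_*)=z_*$. Let $R_*$ be the ray landing at $z_*$ with $F^k(R_*)=R$. Its lift ending at $w_*$ has the form $\sigma(t)=L(t+\ii\delta)$. This defines $\delta$, and $\theta_*$ is the angle of $R_*$. Increase $k$, if necessary, so that (\ref{theta}) holds for $|\im\ell|\le|\delta|$.

Let $e$ be the path that follows $\sigma$ from $t=1$ down to $w_*$, and then follows $S\circ\sigma$ from $t=\infty$ down to $t=1$. It is a compact path in $X$ from $\sigma(1)$ to $S(\sigma(1))$.

{\bf Step 3. The perturbed ray.} Since $\delta_a-\delta=2^{-qa}\delta_a$, the ray $F_a^k(\gamma_a)$ has angle $\theta+2^{q(k-a)}\delta_a/2\pi$. In particular $F_a^a(\gamma_a)=\gamma_a$. With $k$ large, (\ref{gate}) gives
\begin{equation}\label{fundamental}
F_a^k(\gamma_a(t))=\psi_a\big(L_a(2^{qa}t+\ii\delta_a)+k-a\big)\qquad(2^{-qa}\le t\le1).
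\end{equation}
By (F1) and (F2), this path converges to a tail of $R$ followed by $\Phi^{-1}(\sigma+k)$, the latter run from $t=\infty$ to $t=1$. The limit is $F^k\circ\psi(e)$, and $F^k\circ\psi$ is locally univalent along $e$. Therefore $\gamma_a[2^{-qa},1]=\psi_a(e_a)$ for paths $e_a\to e$ starting at $L_a(1+\ii\delta_a)$. By (\ref{fundamental}), $E_a$ sends the end of $e_a$ to its beginning.

Now lift $e_a$ repeatedly under $E_a$, each lift starting where the previous path ends. The $n$-th lift converges to $S^n(e)$, which lies in $V$ for $n\ge1$ and in $\Pi$ for some $n=n_0$. From then on we use the local inverse of $E_a$, so the lifts stay in $\Pi$ and tend to $+\ii\infty$. Let $\Gamma_a$ be the concatenation of $e_a$ and all these lifts. By (\ref{return}) we have $\psi_a(\Gamma_a)=\gamma_a(0,1]$, and by (F3) the ray lands at $z_a$.
\end{proof}

\begin{proof}[{\bf Proof for Proposition \ref{step}}]
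The rays $\gamma_a^j=F_a^j(\gamma_a)$, $0\le j<a$, are the rays landing at $z_a$, listed in cyclic order. Their directions of arrival differ successively by $2\pi/a$.

{\bf The boundary of $W_a$.} The final parts of $\gamma_a$ and $\alpha_a$ are images of paths in a fixed high half-strip, with that of $\gamma_a$ on the left. By (F3), the rays bounding $W_a$ are $\gamma_a^j$ and $\gamma_a^{j+1}$ for some bounded $j\ge0$. Passing to a subsequence, we assume that $j=j_0$ is constant. The two angles differ by at most $1/a$, so $2^{qj_0}\theta_*$ is fixed under multiplication by $2^q$. Hence it equals $\theta$. Together with the standard facts listed above, this gives (1).

For $j_0\le j\le a$, the angle of $\gamma_a^j$ is $\theta+2^{q(j-a)}\delta_a/2\pi$. By (\ref{gate}), for a large constant $T$,
\begin{equation}\label{trunk}
\gamma_a^j(t)=\psi_a\big(L_a(t+\ii2^{q(j-a)}\delta_a)\big)\qquad\text{for }t\ge2^{-qa}\max\{T,2^{qj}\}.
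\end{equation}
For $j=j_0$ and $j=j_0+1$, the rest of $\gamma_a^j$ is described by the last assertion of Lemma \ref{ray}. Hence the tails below $s$ of these two rays accumulate only in $\overline B\cup R(0,s]$. This is half of (2).

These two tails and a short equipotential arc bound a closed Jordan domain containing $K_{c_a}\cap\overline{W_a}$. The continuum $\overline B\cup R(0,s]$ does not separate the plane, and $s$ is arbitrary. Therefore
\begin{equation}\label{limb}
K_{c_a}\cap\overline{W_a}\ \text{ accumulates only in }\overline B.
\end{equation}

{\bf Proofs of (3) and (4).} For $j\le a$ larger than a constant, the tail of $\gamma_a^j$ below $2^{q(j-a)}$ is $\psi_a(\Gamma_a+j-a)$. Combine this with (\ref{trunk}) and (F2). For each $\varepsilon>0$ we obtain $s$ and $j_1$ such that, for large $a$, the tails below $s$ of all $\gamma_a^j$ with $j_1\le j\le a-j_1$ lie within $\varepsilon$ of $z$. So (4) holds with $\gamma_a^*=\gamma_a^{\lfloor a/2\rfloor}$.

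If $j_1$ is large, the angles of these rays are close to $\theta$, while that of $\gamma_a$ is close to $\theta_*\ne\theta$. The sector between two consecutive ones is therefore the narrow side. Closing it by a short equipotential arc, we see that its ear lies within $2\varepsilon$ of $z$.

A bounded number of ears remain. Some are bounded forward iterates of $B_a$, and by (\ref{limb}) these accumulate only in $\overline B$. Each of the others is mapped onto $B_a$ by a bounded iterate $F_a^n$. A Hausdorff limit of such ears is a continuum in $F^{-n}(\overline B)\subset K_c$ that contains $z$. Near $z$ the set $F^{-n}(\overline B)$ coincides with $\overline B$. Since $z$ separates $K^W$ from the rest of $K_c$, the limit lies in $K^W$. This proves (3).

{\bf The other half of (2).} The following argument is a special case of the analysis of limits of rays by Petersen and Zakeri \cite{PZ}. Let $\Lambda$ be the intersection of $K_c$ with a Hausdorff limit of the closed tails of angle $\theta^\pm$. Outside $K_c$ this limit is $R^\pm(0,s]$, so $\Lambda$ is a continuum containing $z$.

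A point $x_a$ of the perturbed ray is at bounded hyperbolic distance from $F_a(x_a)$ in $\Omega_{c_a}$. If $x_a\to x\in\partial K_c$, then ${\rm dist}(x_a,K_{c_a})\to0$, because repelling cycles persist. Hence $F(x)=x$. So $\Lambda\cap\partial K_c$ consists of fixed points of $F$.

In particular, $\Lambda$ meets the boundaries of the ears only at $z$. Removing the ears from $\Lambda$ therefore leaves a continuum $\Lambda'\ni z$. Its intersection with a non-periodic Fatou component is open and closed in $\Lambda'$, hence empty. The remaining periodic components and fixed points stay away from $z$. Thus $z$ is isolated in $\Lambda'$, and $\Lambda\subset Z$.

{\bf Proof of (5).} Let $O$ be a small disk about $z$. For large $a$, the component of its preimage under the cosine covering of $(c_a,z_a)$ that contains $p$ is a double cover of $O$, branched over $z_a$. Its deck transformation is $\xi\mapsto2p-\xi$.

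Fix a small $s$ and a large $T$. We compute $\omega_a$ along a path in $\overline{W_a}\setminus\{z_a\}$ made of three pieces.

The first piece follows $\gamma_a^{j_0}$ from $\infty$ to potential $s$. It converges to $R[s,\infty)$, and its lift ends in the above component.

The second piece $\beta_a$ follows the same ray on to potential $2^{-qa}T$. By (\ref{trunk}), it is the $\psi_a$-image of a path in $T_a$ from a point $w_1$ to a point $w_2-a$. Here $w_1$ and $w_2$ converge as $a\to\infty$, with $\re w_1$ very negative and $\re w_2$ very positive. By (F2), $\beta_a\subset O$.

The third piece follows the ray until it is very near $z_a$, crosses within $\overline{W_a}$ to $\alpha_a$, and follows $\alpha_a$ to $c_a$. The crossing turns about $z_a$ by $O(1/a)$. By (F3), it is homotopic in a punctured neighborhood of $z_a$ to the $\psi_a$-image of a horizontal segment. By Lemmas \ref{axis} and \ref{ray}, the third piece then lies in a fixed compact subset of $B$, apart from the image of a path in a fixed high half-strip. On that half-strip $\psi_a$ omits $z_a$ and $c_a$, so we may push this path down to its base. We may thus assume that the third piece lies in a fixed Jordan domain $B_0\Subset B$ containing $c$.

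We compare $\beta_a$ with another path $\beta_a'\subset O$ having the same ends. Choose $w_3$ high above $w_2$. The path $\beta_a'$ is the $\psi_a$-image of a path going up from $w_1$ and across to $w_3$, followed by the $\psi_a$-image of the segment from $E_a(w_3)-a$ down to $w_2-a$. These fit together by (F4). As $a\to\infty$, $\beta_a'$ converges to a path that leaves $R(s)$ inside the repelling petal, enters $B$ through the upper part of that petal, and then stays in $B$. Within the petal it can be deformed into $\overline W\setminus\{z\}$. So if $\beta_a$ is replaced by $\beta_a'$, the lift of the whole path ends at $\omega$ for large $a$.

It remains to find the winding number about $z_a$ of the loop formed by $\beta_a$ and $\beta_a'$. It is computed by the increment of $\log(\psi_a-z_a)$ from $w_3$ to $E_a(w_3)-a$, and it does not change as $w_3$ moves upward. By (F3) and (F4), this increment tends to $-2\pi\ii$. So the winding number is odd. The lifts of $\beta_a$ and $\beta_a'$ therefore end at points symmetric about $p$, and $\omega_a=2p-\omega$.
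\end{proof}

\section{Prescribed Winding}\label{tower}

We now iterate Proposition \ref{step} and prove Theorem \ref{winding}. The essential point is that the errors do not accumulate.

Start with $c_0=-\frac34$ and $z_0=-\frac12$. Let $D=\{|x-z_0|<\frac1{10}\}$. Let $\Sigma_0$ be the ray of angle $\frac13$, run from $z_0$ to $\infty$. Split it into an initial piece in $D$ and a remainder $\Sigma_\infty$. A path is {\bf admissible} if it consists of a path in $D$ followed by $\Sigma_\infty$.

For marked pairs in a small neighborhood of $(c_0,z_0)$, the disk $D$ contains only one branch value, and the components of its preimage have bounded diameter. Also, $\Sigma_\infty$ stays away from the branch values and has an asymptotic direction. So all paths in $D$ and all admissible paths have oscillation at most some constant $C_0$. Put
\[C_1=2C_0+2\pi,\qquad C_2=2(2C_0+C_1+2)+2\pi.\]

\begin{lemma}\label{induction}
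There is a sequence of satellite parabolic parameters $c_n$ such that $(c_n,z_n)$ converges to a marked pair $(c,z)$, and there are potentials $1>t_0>t_1>\cdots\to0$, with the following properties. Write $I_n=[\theta_n^-,\theta_n^+]$ and $\xi=\xi_{c,z}$.
\begin{itemize}
\item[(a)] The positions satisfy $2\pi\le|\omega_{n+1}-\omega_n|\le2C_1$. The sign of $\omega_{n+1}-\omega_n$ may be chosen freely after $\omega_0,\ldots,\omega_n$ are known.
\item[(b)] $I_{n+1}$ lies in the interior of $I_n$, within distance $t_{n+1}$ of one of its endpoints.
\item[(c)] The rays of $Q_c$ with angles $\theta_n^\pm$ land at a common point, and the open sector between them contains $c$ and $z$. These landing points are distinct for consecutive $n$.
\item[(d)] $|\re\xi(t+2\pi\ii\theta_n^\pm)-\omega_n|\le C_1+2C_2+2$ for $0<t\le t_n$.
\end{itemize}
\end{lemma}
\begin{proof}
We carry along two hypotheses on the marked pair $(c_n,z_n)$.
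\begin{itemize}
\item[(H1)] There is an admissible path $\Sigma_n$ that leaves $z_n$ along a ray and meets $Z_n$ only at its initial point.
\item[(H2)] The tails of $R_n^\pm$ below $t_n$ have oscillation at most $C_2$.
\end{itemize}
Both hold for $n=0$ if $t_0$ is small. By (H1) and Lemma \ref{barrier}, a path in $B_n$ from $c_n$ to $z_n$ has oscillation at most $C_1$. Hence $\pi\le|p_n^\pm-\omega_n|\le C_1$. Apply Proposition \ref{step} to $c_n$. By (\ref{symmetric}), the choice of $R$ gives $\omega_a-\omega_n$ either sign. We will take $c_{n+1}=c_a$ for a large $a$, and then (a) holds.

Choose $s'$ so small that $R(0,s']\subset D$, and that $R(s')$ can be joined to the initial part of $\Sigma_n$ by a path in $D\setminus(W_n\cup\{z_n\})$. This is possible because $\hat{\bbC}\setminus W_n$ is a closed Jordan domain containing every ray that lands at $z_n$. Let $\Sigma^*$ follow $\gamma_a^*$ from $z_a$ to potential $s'$ and then a short segment to $R(s')$. By Proposition \ref{step}(4), it lies in $D$ for large $a$.

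Let $\Sigma_{n+1}$ consist of $\Sigma^*$, the joining path, and the rest of $\Sigma_n$. Beyond $\Sigma^*$ this is a fixed path that misses $K_{c_n}\cap\overline{W_n}$. So Proposition \ref{step}(3) gives (H1) for $n+1$.

For (H2) we use a second barrier $\Sigma'$. It follows $\Sigma^*$, then runs outward along $R$ until it first meets $\Sigma_n$, if it ever does, and then follows $\Sigma_n$ to $\infty$. For the pair $(c_n,z_n)$, the part beyond $\Sigma^*$ has oscillation at most $C_1+C_0$, by Lemma \ref{barrier}. This part stays away from $c_n$ and $z_n$. So for the pair $(c_a,z_a)$ with $a$ large, $\Sigma'$ has oscillation at most $2C_0+C_1+2$.

Choose $t_{n+1}<\min\{s',t_n/2\}$, independently of $a$, so that the part of $\Sigma'$ beyond $\Sigma^*$ misses $Z_n\cup R_n^\pm(0,t_{n+1}]$. For large $a$, the four tails in Proposition \ref{step}(2), with $s=t_{n+1}$, then miss $\Sigma'$. By Lemma \ref{barrier}, each has oscillation at most $C_2$. In particular (H2) holds for $n+1$. Also (b) holds for large $a$, by Proposition \ref{step}(1).

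For the pair $(c_n,z_n)$, the left side of (d) is at most $C_1+C_2$. On $[t_{n+1},t_n]$ it changes by less than $1$ when we pass to $(c_{n+1},z_{n+1})$. Below $t_{n+1}$ the new tails have oscillation at most $C_2$. So (d) holds for $(c_{n+1},z_{n+1})$, with $1$ to spare.

At $c_{n+1}$, the rays of angles $\theta_n^\pm$ land at a repelling point different from the marked points. Their closures therefore move continuously with the parameter \cite{DH}. Hence (d) and the first assertion of (c) hold, for this $n$, on a closed neighborhood of $(c_{n+1},z_{n+1})$. We may also assume that on this neighborhood the landing points with indices $n$ and $n-1$ stay distinct. We make all later choices inside these neighborhoods and let their diameters tend to zero. The limit is a marked pair, since the set $\{(c,z):c\in\M,\ z\in K_c\}$ is closed.
\end{proof}

For $\theta\in[0,1]$ and $t>0$, let $n(t,\theta)$ be the largest $n$ with $\theta\in I_n$ and $t\le t_n$. If there is none, put $n(t,\theta)=0$.

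\begin{lemma}\label{everywhere}
Uniformly in $t>0$ and $\theta\in[0,1]$, we have $\re\xi(t+2\pi\ii\theta)=\omega_{n(t,\theta)}+O(1)$.
\end{lemma}
\begin{proof}
The function $e^{\ii\xi}$ descends to a univalent function on $\Omega_c$ that omits $0$. By Koebe's theorem, $|\xi'(\ell)|\le4/\re\ell$ for $\re\ell\le1$. Let $n\ge1$. By (b) and (d), we then have $\re\xi=\omega_n+O(1)$ on the arc $\{t=t_n,\ \theta\in I_n\}$ and on the set $\{t_{n+1}\le t\le t_n,\ \theta\in I_{n+1}\}$.

Consider the Jordan domain bounded by the tails below $t_n$ of the four rays with angles $\theta_n^\pm,\theta_{n+1}^\pm$, together with the two arcs of potential $t_n$ over $I_n\setminus I_{n+1}$. By (c), its closure contains no marked point. So the cosine covering has inverse branches on it. The real part of such a branch is harmonic. It has bounded variation in range on the boundary, by (a), (d) and the previous paragraph. The maximum principle gives the estimate for $\theta\in I_n\setminus I_{n+1}$ and $t\le t_n$.

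Finally, the complement of the open sector over $I_1$ is simply connected and contains no marked point. So $\re\xi$ is bounded for $\theta\in[0,1]\setminus I_1$. It is also bounded for $t\ge t_1$.
\end{proof}

\begin{proof}[{\bf Proof for Theorem \ref{winding}}]
We first define $\rho$, for any choice of signs in Lemma \ref{induction}. Regard $\eta=e^{\ii\xi}$ as a function on $\Omega_c$. Let $x_*$ be a point of $K_c$ with largest real part. It differs from $c$ and $z$, since $0\in K_c$. Along the half-line $\Xi=x_*+(0,\infty)$, the function $\eta$ has a limit $\eta_*\ne0$ at $x_*$. Put
\[\rho(y)=\frac{z+c}{2}+\frac{z-c}{4}\left(\rho_1(y)+\frac1{\rho_1(y)}\right),\qquad \rho_1(y)=\frac{\eta_*y^2}{2y-1}.\]
The poles of $\rho$ are $0,\frac12,\infty$, and its finite critical values are $c,z,x_*$. Hence each component of $\rho^{-1}(\Omega_c\cup\{\infty\})$ contains exactly one pole, and the branch $Y$ exists. It satisfies $\rho_1\circ Y=\eta$, so
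\[2\arg Y=\re\xi+\arg(2Y-1)+{\rm const}.\]

The two lifts of $\eta(\Xi)$ under $\rho_1$ meet at $y=1$. They form a piecewise smooth arc from $\frac12$ to $\infty$ with limiting directions at both ends. The set $Y(\Omega_c\setminus\Xi)$ misses this arc, so $\arg(2Y-1)$ is bounded on $\Omega_c\setminus\Xi$. Since $\Xi$ lands on $K_c$, the curve $\varphi_c(\Xi)$ lands on the unit circle, and the external angle is bounded along $\Xi$. Thus $\arg(2Y-1)$ is bounded on the strip $0\le\theta\le1$. By Lemma \ref{everywhere},
\begin{equation}\label{argY}
\arg Y\big(b_c(t+2\pi\ii\theta)\big)=\tfrac12\,\omega_{n(t,\theta)}+O(1).
\end{equation}
As $Y$ is univalent and omits $0$, Koebe's theorem shows that changing $t$ by a factor of at most $2$ changes the left side by $O(1)$.

Now we choose the signs. Let $g_1,g_2,\ldots$ be dense in $C[0,1]$. We proceed in blocks. Suppose that $\omega_0,\ldots,\omega_n$ are known at the beginning of the $l$-th block. Take $k\ge l$ with
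\[3^{-k}\max_{j\le n}|\omega_j-\omega_n|<1/l.\]
Take $P$ so large that $2\cdot3^kg_l$ varies by at most $1$ on each interval of length $1/P$. The steps in (a) are longer than $1$. By always stepping towards the target, we arrange that
\[\left|\omega_{n+j}-\omega_n-2\cdot3^k\big(g_l(j/P)-g_l(0)\big)\right|\le2C_1\qquad(0\le j\le P).\]

Let $\tau$ be an increasing embedding with $\tau(j/P)=\theta_{n+j}^-$. Choose $m$ with $5\le2^mt_{n+P}\le10$, and put $\kappa=g_l(0)-3^{-k}\omega_n/2$. Then $n(t_{n+P},\tau(x))=n+\lfloor Px\rfloor$. Also $n(t,\theta)\le n+P$ whenever $t\ge t_{n+P}$. By (\ref{argY}), both (i) and (ii) hold for $g_l$ with $\varepsilon=1/l+O(3^{-l})$. Every $g\in C[0,1]$ is the limit of a subsequence of the $g_l$, so the proof is complete.
\end{proof}

\section{A Universal Rational Map}\label{realization}

In this section we prove Theorem \ref{universal}. The next lemma allows us to prescribe only the part of the dynamics that we use.

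\begin{lemma}\label{runge}
Let $U\subset\bbC$ be bounded and open. Let $f_0$ be holomorphic near $\overline U$, with no critical point on $\partial U$ and with $f_0(\partial U)\cap\overline U=\emptyset$. Then $f_0|_{\overline U}$ extends to a self-map of $\hat{\bbC}$ that is quasiconformally conjugate to a rational map, and for which $\partial U$ lies in an attracting basin.
\end{lemma}
\begin{proof}
Take a compact neighborhood $\mathcal N$ of $f_0(\partial U)$ that misses $\overline U$, and an open disk $\mathcal N_0\subset\mathcal N$. Let $\chi$ be a smooth cutoff function equal to $1$ on $\overline U$. Take its support so small that it misses $\mathcal N$, and that the collar $\mathcal C={\rm supp}\,\chi\setminus U$ contains no critical point and is mapped into the interior of $\mathcal N$.

By Runge's theorem, there is a rational function $f_1$ that is arbitrarily close to $f_0$ near ${\rm supp}\,\chi$, and to the center of $\mathcal N_0$ on $\mathcal N$. Then $\chi f_0+(1-\chi)f_1$ is $C^1$-close to $f_0$ on $\mathcal C$ and holomorphic elsewhere, so it is quasiregular. It maps $\mathcal C$ into $\mathcal N$, and $\mathcal N$ into a compact subset of $\mathcal N_0$. Each orbit thus meets $\mathcal C$ at most once. Shishikura's surgery principle \cite[Lemma 1]{Sh87} gives the conjugacy.
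\end{proof}

Let $c,\rho,Y$ be given by Theorem \ref{winding}, and write $G=G_c$, $b=b_c$. The sets $\rho^{-1}(\{G\le10\})$ and $Y(\Omega_c\cup\{\infty\})$ stay away from $0$ and $\infty$. Fix an integer $N\ge2$ such that $\big|\log|y|\big|<N/4$ on both. Define $f_0$ on four sets with disjoint closures:
\[
\begin{array}{ll}
U_0=\{G<5\},& f_0=Q_c;\\[2pt]
U_1=\{6<G<9\},& f_0(b(\ell))=b(N\ell);\\[2pt]
U_2=\{7N<G<8N\},& f_0(b(\ell))=b(3\ell-15N);\\[2pt]
U_3=\{b(\ell):\ G(\rho(e^{\ell-13N/2}))<10\},\quad& f_0(b(\ell))=\rho(e^{\ell-13N/2}).
\end{array}
\]
Note that $\overline{U_3}\subset\{6N<G<7N\}$. Let $U$ be the union of the four sets. On $f_0(\partial U)$, the function $G$ takes only the values $10,6N,9N$. So Lemma \ref{runge} applies.

Let $f$ be the resulting rational map and $J$ its Julia set. All remaining assertions are topological, so we suppress the conjugacy and regard $f$ as equal to $f_0$ on $\overline U$. The set $\partial K_c$ and the curve $\{G=15N/2\}$ are invariant, and they are accumulated by preimages of $\partial U$. Hence both lie in $J$.

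Let $\bbS=\{6N\le\re\ell\le9N\}$. A {\bf vertical arc} is an embedding of $[0,1]$ in the line $\{\re\ell=15N/2\}$.

\begin{lemma}\label{bonding}
Let $\iota$ be a vertical arc, let $g:[0,1]\to[0,1]$ be a continuous surjection, and let $\varepsilon>0$. Then there are a closed Jordan domain $\Delta\subset\{7N<\re\ell<8N\}$, a holomorphic map $h:\bbS\to{\rm int}\,\Delta$, a vertical arc $\iota'$ and an integer $n$ such that:
\begin{itemize}
\item[(1)] $\Delta$ lies within $\varepsilon$ of $\iota([0,1])$, and $|h\circ\iota'-\iota\circ g|<\varepsilon$;
\item[(2)] $h$ is injective near $\iota'([0,1])$;
\item[(3)] $f^n\circ b\circ h=b$, and $b(\partial\Delta)$ lies in the attracting basin of Lemma \ref{runge}.
\end{itemize}
Moreover, the orbits of points of $b(h(\bbS))$ begin with exactly $k$ visits to $U_2$, where $k$ is as large as we wish.
\end{lemma}
\begin{proof}
Apply Theorem \ref{winding} to the function $\im(\iota\circ g)$ and to $\varepsilon/3$. Choose $j\in\bbZ$ with $|2\pi j3^{-k}-\kappa|\le\pi3^{-k}$. On $\Omega_c\cup\{\infty\}$ consider the univalent function
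\[\widetilde Y=\tfrac{15}2N+3^{-k}\left(\log Y-N+2\pi\ii j\right).\]
Put
\[\Delta=\widetilde Y\big(\{G\ge5\cdot2^{-m}\}\cup\{\infty\}\big),\quad h(\ell)=\widetilde Y\big(b(2^{-m}\ell/N)\big),\quad\iota'=\tfrac{15}2N+2\pi\ii\,2^mN\tau.\]
For large $k$, assertion (1) follows from (i) and (ii). Assertion (2) holds because $\tau([0,1])$ is shorter than $1$.

If $0<G(x)<10$, the point $b(\widetilde Y(x))$ makes $k$ visits to $U_2$ and one visit to $U_3$, and then arrives at $x$. For $x=b(2^{-m}\ell/N)$ we have $f^{m+1}(x)=b(\ell)$. For $G(x)=5\cdot2^{-m}$ we have $f^m(x)\in\partial U_0$. This gives (3) with $n=k+m+2$.
\end{proof}

\begin{proof}[{\bf Proof for Theorem \ref{universal}}]
Write the given continuum as
\[X=\{(x_0,x_1,\ldots):\ x_{n-1}=g_n(x_n)\},\]
where each $g_n$ is a continuous surjection of $[0,1]$. Give it the metric $d(x,x')=\sum2^{-n}|x_n-x_n'|$.

{\bf The nested disks.} Let $\iota_0(x)=15N/2+\ii x$ and $H_0=b$. Inductively, apply Lemma \ref{bonding} to $\iota_{n-1}$, $g_n$ and a number $\varepsilon_n$ specified below. Call the resulting objects $\Delta_n,h_n,\iota_n$, and put
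\[H_n=H_{n-1}\circ h_n,\qquad D_n=H_{n-1}(\Delta_n),\qquad e_n(x)=H_n(\iota_n(x_n))\quad(x\in X).\]
The last formula also defines $e_0$.

Suppose that $H_{n-1}$ is injective near $\iota_{n-1}([0,1])$. For small $\varepsilon_n$ it is then injective on $\Delta_n$, and so $H_n$ is injective near $\iota_n([0,1])$. Thus the $D_n$ are closed Jordan domains, their boundaries lie in the attracting basin, and $D_{n+1}\cup e_n(X)\subset{\rm int}\,D_n$.

If $e_n(x)=e_n(x')$, then $x_n=x_n'$, and so $d(x,x')\le2^{-n}$. By compactness there is $\mu_n\in(0,1)$ such that $|e_n(x)-e_n(x')|\ge\mu_n$ whenever $d(x,x')\ge2^{1-n}$. Put $r_n=4^{-n}\min_{j<n}\mu_j$. We choose $\varepsilon_n$ so small that
\begin{equation}\label{close}
|e_n-e_{n-1}|<r_n\quad\text{and}\quad D_n\text{ lies within $r_n$ of }e_{n-1}(X).
\end{equation}
This is possible by Lemma \ref{bonding}(1) and the surjectivity of the coordinate projections of $X$.

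The maps $e_n$ converge uniformly to a map $e$ with $|e-e_n|\le\mu_n/3$. Hence $e$ is injective. By (\ref{close}), its image is $K=\bigcap_nD_n$. So $K$ is homeomorphic to $X$.

{\bf $K$ is a wandering component.} The orbits of points of $K$ stay in $\overline U$. Being arc-like, $K$ has empty interior, so each of its points is a limit of points of the curves $\partial D_n$. These curves lie in the basin of a fixed point outside $\overline U$. Therefore $K\subset J$, and $K$ is a component of $J$.

Each $f^n(K)$ misses $\partial U$, and so lies in exactly one of $U_0,\ldots,U_3$. The resulting itinerary has arbitrarily long finite runs of $U_2$, if we let $k\to\infty$ in the successive applications of Lemma \ref{bonding}. It is then not eventually periodic, and $K$ is wandering.

{\bf $K$ is buried.} The set $\rho^{-1}(\partial K_c)$ separates $0$ from $\infty$. Its copy in $U_3$ lies in $J$ and separates $\{G=6N\}$ from $\{G\ge7N\}$. Lift this copy to $\bbS$ and apply $H_n$. We obtain a compact subset of $J$ that separates $D_{n+1}$ from $\partial D_n$. A Fatou component whose closure meets $K$ would therefore lie in every $D_n$, which is impossible.

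{\bf $K$ is an atom.} The curve $H_n(\{\re\ell=15N/2\})$ lies in $J$ and contains $e_n(X)$. Let $J_n\subset D_n$ be the Julia component containing it. Each $J_n$ is preperiodic, and so differs from $K$. Moreover $J_n\to K$ in the Hausdorff metric. Passing to a subsequence, we may assume that the $J_n$ are distinct. Their images in the quotient of $J$ by its atoms are distinct components of a Peano compactum, so the diameters of these images tend to zero. Hence the image of $K$ is a point. As atoms are connected, $K$ is an atom.
\end{proof}

\section{Examples}\label{examples}

To obtain Theorem \ref{range}, we only need arc-like continua with suitable lambda functions.

\begin{exam}\label{finite}
Let $X$ be a non-degenerate arc-like continuum, with surjective bonding maps $g_n$. Extend each $g_n$ continuously to $[0,2]$, so that it maps $[1,\frac32]$ onto $[0,1]$ and maps $[\frac32,2]$ increasingly and linearly onto $[1,2]$. The new inverse limit $X'$ is arc-like. It is the union of $X$ and a dense, relatively open copy of $[0,\infty)$, formed by the points that have a coordinate greater than $1$.

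Collapsing $X$ turns $X'$ into an arc. So the atoms of $X'$ outside $X$ are points, and the other atoms lie in $X$. The quotient of $X'$ by its atoms is thus a compactification of $[0,\infty)$ whose remainder is the image of $X$. It is a Peano continuum, hence arcwise connected, and this forces the remainder to be a point. So $X$ is an atom of $X'$, and $\lambda_{X'}=1+\lambda_X$ on $X$.

Starting from an arc, we obtain for each $n\ge0$ an arc-like continuum whose lambda function takes the value $n$ at one of its points.
\end{exam}

\begin{exam}\label{infinite}
Let $X$ be a Knaster continuum or the pseudo-arc. A non-degenerate Peano continuum is the union of two proper subcontinua, and this property pulls back under monotone surjections. As $X$ is indecomposable, it is its own only atom. Hence $\lambda_X=\infty$ on $X$.
\end{exam}

\begin{proof}[{\bf Proof for Theorem \ref{range}}]
Let $K$ be a component given by Theorem \ref{universal}. Since $K$ is a non-degenerate atom of $J$, we have $\lambda_J=1+\lambda_K$ on $K$. Since $K$ is buried, we have $\tilde\lambda_J=0$ on $K$. Examples \ref{finite} and \ref{infinite} now give all positive integers and $\infty$. Both functions vanish on the Fatou set.
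\end{proof}

The construction leaves some matters open. It gives no bound on the degree of $f$, because of the use of Runge's theorem. The Julia set it produces is disconnected. Finally, the poles of $\rho$ are essential, so the method does not apply to polynomials.

\begin{que}
What is the least degree of a rational map satisfying Theorem \ref{universal}? Can the lambda function of a polynomial Julia set take a finite value greater than one?
\end{que}

\end{document}
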